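\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathbb{S}^{d-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\lw}{\preccurlyeq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title[Stochastic acceleration without mixing]{Stochastic Acceleration and the Linear Landau Equation for Gaussian Potentials without Mixing}
\author{Claude}
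\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a classical particle in a weak stationary Gaussian potential converges, on the kinetic time scale, to the momentum diffusion of Kesten and Papanicolaou. The result holds in every dimension $d\ge2$ and its hypotheses involve only the covariance. No mixing is required: the potential may be real analytic, and its correlations may decay like an arbitrarily small power of the distance. We deduce that solutions of the random Liouville equation converge weakly, in probability, to solutions of the linear Landau equation.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the weak coupling limit of the Liouville equation with a random potential. In macroscopic variables the problem is
\begin{equation}\label{liouville}
\left\{\begin{array}{l}
\partial_tf^\delta+v\cdot\nabla_xf^\delta-\delta^{-1}\nabla V(x/\delta^2)\cdot\nabla_vf^\delta=0,\\
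f^\delta|_{t=0}=f^{\mathrm{in}},
\end{array}\right.
\end{equation}
where $x,v\in\R^d$, $d\ge2$, and $\delta>0$ is small. The potential $V$ is a centered stationary Gaussian field with smooth covariance $R(x)\coloneqq\E[V(x)V(0)]$. The characteristics of \eqref{liouville} solve
\begin{equation}\label{char}
\dot X^\delta=U^\delta,\qquad \dot U^\delta=-\delta^{-1}\nabla V(X^\delta/\delta^2).
\end{equation}
They describe a particle which moves in the potential $\delta V$ for a time of order $\delta^{-2}$. The many small deflections of the particle should add up to a diffusion of its velocity, so the expected limit of \eqref{liouville} is the \textit{linear Landau equation}
\begin{equation}\label{landau}
\partial_tf+v\cdot\nabla_xf=\mathrm{div}_v\big(D(v)\nabla_vf\big),\qquad D(v)\coloneqq\int_0^\infty\Gamma(sv)\,ds,\qquad \Gamma\coloneqq-\nabla^2R.
\end{equation}

This model describes a test charge in a plasma with weak electric fluctuations, and rays of sound or light in a slightly inhomogeneous medium. It is also the usual model of branched flow \cite{Kaplan}. A standard choice in these applications is the covariance $R(x)=e^{-|x|^2/2}$.

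The justification of \eqref{landau} is known as the stochastic acceleration problem. Kesten and Papanicolaou \cite{KP} solved it for $d\ge3$ under a quantitative strong mixing condition on the force. In the plane the trajectory crosses itself. This case was treated by D\"urr, Goldstein and Lebowitz \cite{DGL} for Poisson scatterers of finite range, and by Komorowski and Ryzhik \cite{KR2} for mixing potentials. Still under mixing assumptions, Bal, Komorowski and Ryzhik \cite{BKR} obtained self-averaging from a two-particle limit theorem, and Komorowski and Ryzhik \cite{KR1} obtained error estimates and spatial diffusion. Related diffusion limits were proved for grazing collisions with compactly supported scatterers \cite{DR} and for a particular time dependent Gaussian field \cite{EP}. The difficulties created by interactions of infinite range are discussed in \cite{NSV}.

Mixing is a strong restriction for Gaussian fields, and it does not follow from any rate of decay of $R$. For $R(x)=e^{-|x|^2/2}$ the field is real analytic, so its restriction to any ball determines it everywhere. Its mixing coefficients do not decay at all, and none of the theorems above applies. This contrasts with the quantum weak coupling limit, where conditions on the covariance suffice \cite{Spohn,EY}. To our knowledge, it has remained open whether \eqref{landau} can be derived under conditions on the covariance alone, even in this example. We give a positive answer.

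Write $\jp x\coloneqq(1+|x|^2)^{1/2}$. We suppose that $R\in C^\infty(\R^d)$ and that, for some $\kappa\in(0,1]$,
\begin{equation}\tag{\textbf{R}}\label{R}
|\nabla^2R(x)|\le C\jp x^{-2-\kappa},\qquad |\nabla^3R(x)|+|\nabla^4R(x)|\le C\jp x^{-3-\kappa}.
\end{equation}
Then $D(v)v=0$ (see Lemma \ref{lem:gradR}), and we ask that the diffusion be non-degenerate in the remaining directions:
\begin{equation}\tag{\textbf{D}}\label{D}
D\in C^\infty(\R^d\setminus\{0\}),\qquad D(v)\text{ is positive definite on }v^\perp\text{ for all }v\neq0.
\end{equation}
Both \eqref{R} and the smoothness of $D$ hold as soon as $|\partial^\alpha R(x)|\le C_\alpha\jp x^{-\kappa-|\alpha|}$ for all $\alpha$. In particular, \eqref{R} and \eqref{D} hold in the following cases, in each of which $V$ is real analytic:
\begin{itemize}
\item $R(x)=e^{-|x|^2/2}$;
\item $R(x)=\jp x^{-\kappa}$, for any $\kappa>0$;
\item $V$ has a smooth, compactly supported spectral density which does not vanish identically on any hyperplane through the origin.
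\end{itemize}

By the \textit{Landau diffusion} we mean the process $(X,U)$ with generator $v\cdot\nabla_x+\mathrm{div}_v(D\nabla_v)$. Its speed $|U|$ is constant. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and assume \eqref{R} and \eqref{D}. Let $q\ge1$, $T>0$, and let $(X_i^{\mathrm{in}},U_i^{\mathrm{in}})\in\R^d\times(\R^d\setminus\{0\})$, $1\le i\le q$, have distinct positions. Let $(X_i^\delta,U_i^\delta)$ be the solutions of \eqref{char} with these initial data, all in the same potential $V$. As $\delta\to0$, the family $(X_i^\delta,U_i^\delta)_{1\le i\le q}$ converges in law in $C([0,T];\R^{2dq})$ to $q$ independent Landau diffusions with the same initial data.
\end{theorem}

Since the particles become independent, no averaging over the potential is needed at the level of \eqref{liouville}.

\begin{theorem}\label{thm:liouville}
Let $d\ge2$, assume \eqref{R} and \eqref{D}, and let $f^{\mathrm{in}}\in L^1(\R^{2d})$. Let $f$ be the solution of \eqref{landau} obtained by evolving $f^{\mathrm{in}}$ with the Landau diffusion. Then, for all $t\ge0$ and $\psi\in C_b(\R^{2d})$,
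\[
\lim_{\delta\to0}\E\left|\int_{\R^{2d}}\psi\,\big(f^\delta(t)-f(t)\big)\,dxdv\right|^2=0.
\]
\end{theorem}

Let us describe the method. The proofs in \cite{KP,DGL,KR1,KR2} condition on the potential in the region which the particle has visited. For an analytic field this leaves no randomness. A direct Gaussian integration by parts is no better: it produces the derivative of the trajectory with respect to $V$, for which only exponential bounds are available. We condition on less, namely on a discrete \textit{skeleton} $Z=(Z_j)$ of the trajectory. It records the deflection and the transverse displacement across successive short windows. The speed need not be recorded, because energy conservation determines it. The skeleton solves a causal recursion $Z_j=\Phi_j(Z_{<j};V)$, so that formally
\begin{equation}\label{formal}
\E\big[\Psi(Z)F(V)\big]=\int\Psi(\zeta)\,\E\Big[F(V)\prod_j\boldsymbol\delta\big(\zeta_j-\Phi_j(\zeta_{<j};V)\big)\Big]d\zeta,
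\end{equation}
with no Jacobian. In the inner expectation $\zeta$ is frozen. Each $\Phi_j$ then involves only one window and is almost linear in $V$, and the instability of the flow plays no role. Integration by parts in \eqref{formal} shows that, given the skeleton, the force at distance $m$ from the past trajectory has mean of order $m^{-1-\kappa}$, up to a small power of $\delta^{-1}$. This suffices once it is used at all dyadic distances between $\delta^{-1/5}$ and nearly $\delta^{-1}$.

Several ingredients are borrowed. The linear extrapolation of the trajectory and the use of stopping times come from \cite{KP}; see also \cite{KR1}. The use of transversality of self-crossings in the plane comes from \cite{DGL,KR2}. The integration by parts is a localized form of the usual one in Malliavin calculus \cite{Nualart}. The absence of a Jacobian in \eqref{formal} is familiar from the functional formalism of \cite{MSR}, and conditioning Gaussian disorder on the outputs of an iteration is a known device for spin glasses \cite{Bolthausen}.

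Section \ref{sec:prelim} collects facts about the field, the limiting diffusion and the motion across one window. Section \ref{sec:cond} contains the estimate on conditional expectations. In Section \ref{sec:conv} we compute the drift and prove the two theorems.

\section{Preliminaries}\label{sec:prelim}

We fix the data of Theorem \ref{thm:main} and work in microscopic variables, in which the particles solve $\ddot x=-\delta\nabla V(x)$. Put
\[
u_i\coloneqq|U_i^{\mathrm{in}}|,\qquad x_{i,0}\coloneqq\delta^{-2}X_i^{\mathrm{in}},\qquad\theta_{i,0}\coloneqq U_i^{\mathrm{in}}/u_i,\qquad L\coloneqq(T+1)\max_iu_i.
\]
The length of a window and the number of windows are
\[
w\coloneqq\delta^{-\eta},\qquad n\coloneqq\lceil L/(\delta^2w)\rceil.
\]
Constants $C$ never depend on $\delta$, which is always taken small enough. We write $a\lw b$, or $a=O_w(b)$, if $|a|\le Cw^{C'}b$ with an exponent $C'$ that does not depend on $\eta$. Only finitely many exponents $C'\ge1$ occur, and we fix $\eta>0$ so small that
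\begin{equation}\label{eta}
w^{C'}\le\delta^{-\kappa/20}\quad\text{for all of them}.
\end{equation}
For $\theta\in\Sd$ we set $\Pi_\theta\coloneqq I-\theta\otimes\theta$. The symbols $\nabla_\theta$ and $\mathrm{div}_\theta$ denote the tangential gradient and divergence.

\subsection{The Gaussian field}
Since $R$ is smooth and positive definite, all its derivatives are bounded. Almost surely $V$ is smooth and grows at most linearly, so the flow \eqref{char} is global by conservation of energy.

\begin{lemma}\label{lem:gradR}
We have $|\nabla R(x)|\le C\jp x^{-1-\kappa}$ and $D(v)v=0$.
\end{lemma}
\begin{proof}
By \eqref{R}, $\nabla R$ converges along every ray, at the rate $r^{-1-\kappa}$. Its oscillation on the sphere of radius $r$ is $O(r^{-1-\kappa})$, so the limit is the same on all rays. This limit is zero because $\nabla R$ is odd. Finally, $D(v)v=-\int_0^\infty\frac d{ds}\nabla R(sv)\,ds=\nabla R(0)=0$.
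\end{proof}

For a functional $F$ of the potential, let $\partial_hF(V)\coloneqq\frac d{da}F(V+ah)|_{a=0}$. We recall Gaussian integration by parts \cite[Section 1.2]{Nualart}. Let $A$ belong to the closed linear span of the field, and let $h(x)\coloneqq\E[AV(x)]$. If $F$ is continuously differentiable in the direction $h$, with $F$ and $\partial_hF$ bounded, then
\begin{equation}\label{ibp}
\E[AF]=\E[\partial_hF].
\end{equation}

Next we introduce a smooth cutoff of the large values of $V$. Let $\cB$ be the ball with center $0$ and radius $\max_i|x_{i,0}|+10nw\le C\delta^{-2}$. Fix an integer $r>d$ with $2r\eta\ge2d+10$, and a smooth $\chi_0:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
Q(V)\coloneqq w^{-2r}\sum_{|\alpha|\le4}\int_{\cB}|\partial^\alpha V|^{2r}dx,\qquad\chi\coloneqq\chi_0(Q).
\]
The inequalities of Markov, of Sobolev (on unit balls) and of H\"older give, respectively,
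\begin{equation}\label{cutoff}
\PP(Q\ge1)\le C\delta^{10},\qquad\|V\|_{C^3(\cB)}\le Cw\ \text{ if }Q<3,\qquad|\partial_h\chi|\le C\|h\|_{C^4}\mathbf 1_{\{1\le Q\le2\}}.
\end{equation}
The probability $\tP\coloneqq\chi\PP/\E\chi$ is at distance $O(\delta^{10})$ from $\PP$ in total variation. It is therefore enough to prove Theorem \ref{thm:main} under $\tP$.

\subsection{The limiting diffusion}
Let $\mathcal L\coloneqq\mathrm{div}_\theta(D(\theta)\nabla_\theta)$ on $\Sd$. The matrix $D$ is symmetric and homogeneous of degree $-1$, and $D(v)v=0$. Hence $\mathrm{div}_v(D\nabla_v)$ acts as $u^{-3}\mathcal L$ on the sphere $|v|=u$. We parametrize the $q$ independent Landau diffusions by arc length $s\in[0,L+1]$ and denote their positions and directions by $(\Xi_i,\Theta_i)$. Thus $\Xi_i'=\Theta_i$, and $\Theta=(\Theta_i)_i$ has generator
\[
\mathcal G\coloneqq\sum_{i=1}^qu_i^{-4}\mathcal L_{\theta_i}.
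\]

\begin{lemma}\textup{(No tangencies).}\label{lem:tangency}
Almost surely, for all $(i,s)\ne(j,s')$,
\begin{equation}\label{notangency}
\Xi_i(s)=\Xi_j(s')\quad\Longrightarrow\quad\Theta_i(s)\neq\pm\Theta_j(s').
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{D}, the smooth vector fields $Y_a\coloneqq\sqrt{D(\theta)}\,e_a\cdot\nabla_\theta$ span the tangent space of the sphere. The brackets $[Y_a,\theta\cdot\nabla_x]=(Y_a\theta)\cdot\nabla_x$ span the $x$-directions orthogonal to $\theta$. The brackets $[Y_a,[Y_a,\theta\cdot\nabla_x]]$ supply the last direction, since $\theta\cdot Y_aY_a\theta=-|Y_a\theta|^2$. Thus the parabolic H\"ormander condition holds, and $(\Xi_i,\Theta_i)$ has a transition density which is jointly smooth in the positive time and in both endpoints \cite{Hormander,IK}. By translation invariance and the bound $|\Xi_i'|=1$, this density is bounded for times in $[\varepsilon/2,L+1]$, for each $\varepsilon>0$.

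The initial positions are distinct. By symmetry, it is enough to consider the pairs with $i=j$ and $s-s'\ge\varepsilon$, and those with $i\ne j$ and $s\ge\varepsilon$. We may also work on the event that the $\frac25$-H\"older norm of $\Theta$ is at most a given constant. Suppose that \eqref{notangency} fails for such a pair, and replace $s,s'$ by neighboring points of the grid $\rho\mathbb Z$. At the new times,
\begin{gather*}
|\Theta_i(s)\mp\Theta_j(s')|\le C\rho^{2/5},\qquad|\Xi_i(s)-\Xi_j(s')|\le2\rho,\\
|\Pi_{\Theta_j(s')}(\Xi_i(s)-\Xi_j(s'))|\le C\rho^{7/5}.
\end{gather*}
Given $(\Xi_j,\Theta_j)(s')$, this confines $(\Xi_i,\Theta_i)(s)$ to a set of volume $C\rho^{1+9(d-1)/5}\le C\rho^{14/5}$. There are $O(\rho^{-2})$ pairs of grid points, and we conclude by letting $\rho\to0$.
\end{proof}

\subsection{Motion across one window}
Consider a particle which started with speed $u\in\{u_1,\dots,u_q\}$ at a point where the potential has the value $z$. Its squared speed is $u^2+2\delta(z-V)$ at all later times. With respect to arc length, its direction $\vartheta$ therefore solves
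\begin{equation}\label{ray}
\vartheta'=-\frac{\delta\,\Pi_\vartheta\nabla V}{u^2+2\delta(z-V)}.
\end{equation}
Suppose that the particle passes through $x$ with direction $\theta$, and write its path as a graph $x+s\theta+y(s)$ with $y(s)\in\theta^\perp$. Then \eqref{ray} becomes
\begin{equation}\label{graph}
y''=\delta\,\mathsf A\big(y',\delta(z-V)\big)\nabla V,\qquad y(0)=y'(0)=0,
\end{equation}
where $V$ and $\nabla V$ are evaluated at $x+s\theta+y(s)$, and
\[
\mathsf A(p,a)g\coloneqq-\frac{1+|p|^2}{u^2+2a}\big(\Pi_\theta g-(\theta\cdot g)p\big).
\]
From now on $x,\theta,z$ are regarded as parameters which do not depend on $V$. We define the window map and its linear part, both with values in $\theta^\perp\times\theta^\perp$, by
\begin{align*}
\Phi(V)&\coloneqq-\frac{u^2}{\delta\sqrt w}\Big(y'(w),\frac{y(w)}w\Big),\\
N(V)&\coloneqq\frac1{\sqrt w}\int_0^w\Big(1,1-\frac sw\Big)\,\Pi_\theta\nabla V(x+s\theta)\,ds.
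\end{align*}
The \textit{tube} $\cT$ of the window is the closed unit neighborhood of the segment $[x,x+w\theta]$.

\begin{lemma}\label{lem:window}
Let $|z|\le w^2$ and $\|V\|_{C^3(\cT)}\le Cw$. Then \eqref{graph} has a solution on $[0,w]$, with $|y|+|y'|\lw\delta$ and $|\Phi(V)|\le Cw^{3/2}$. The map $\Phi$ is continuous in the parameters and twice continuously differentiable in $V\in C^3(\cT)$. Moreover,
\begin{align}
|\partial_h\Phi-N(h)|&\lw\delta\|h\|_{C^2(\cT)},\label{first}\\
|\partial_g\partial_h\Phi|&\lw\delta\|g\|_{C^2(\cT)}\|h\|_{C^2(\cT)}.\label{second}
\end{align}
\end{lemma}
\begin{proof}
The matrix $\mathsf A$ is smooth near $(0,0)$, and $\mathsf A(0,0)=-u^{-2}\Pi_\theta$. As long as $|y|+|y'|\le1$ we have $|y''|\le C\delta w$, which proves the first assertions. Continuity and differentiability follow from the dependence of solutions of differential equations on parameters.

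The variations $y_h\coloneqq\partial_hy$ and $y_{gh}\coloneqq\partial_g\partial_hy$ have zero Cauchy data. In their equations the unknown and its first derivative have coefficients $O_w(\delta)$. By \eqref{eta}, these terms can be absorbed on $[0,w]$. The equation for $y_h$ gives first $|y_h|+|y_h'|\lw\delta\|h\|_{C^1(\cT)}$, and then
\[
y_h''=-\delta u^{-2}\Pi_\theta\nabla h(x+s\theta)+O_w\big(\delta^2\|h\|_{C^2(\cT)}\big).
\]
Integration yields \eqref{first}. Since \eqref{graph} is linear in $\nabla V$, each source term in the equation for $y_{gh}$ contains, besides the prefactor $\delta$, at least one of the factors $y_g,y_g',\delta g,y_h,y_h',\delta h$. It involves at most two derivatives of $g$ or $h$ and three of $V$. Hence $|y_{gh}|+|y_{gh}'|\lw\delta^2\|g\|_{C^2(\cT)}\|h\|_{C^2(\cT)}$, which is \eqref{second}.
\end{proof}

\section{Conditioning on the skeleton}\label{sec:cond}

\subsection{Definition of the skeleton}
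For $0\le k\le n$, a \textit{skeleton of length $k$} is a family $\zeta=(\zeta_{i,l})_{1\le i\le q,\,0\le l\le k}$ with
\[
\zeta_{i,0}\in\R,\qquad\zeta_{i,l}\in\R^{2(d-1)}\ \ (l\ge1),\qquad|\zeta_{i,l}|<w^2\ \ (l\ge0).
\]
It determines positions and directions recursively. Identify $\R^{d-1}$ with $\theta_{i,l-1}^\perp$ by an orthonormal frame, write $(p,y/w)\coloneqq-\delta\sqrt w\,u_i^{-2}\zeta_{i,l}$, and set
\[
x_{i,l}\coloneqq x_{i,l-1}+w\theta_{i,l-1}+y,\qquad\theta_{i,l}\coloneqq\frac{\theta_{i,l-1}+p}{|\theta_{i,l-1}+p|}.
\]
The initial frames are fixed. Each frame is carried to the next step by the smallest rotation taking $\theta_{i,l-1}$ to $\theta_{i,l}$, so all these objects are continuous in $\zeta$. For $0\le t\le kw$, let $\bar x_i(t)$ be the piecewise linear path with $\bar x_i(lw)=x_{i,l}$, and let $\bar\theta_i(t)\coloneqq\theta_{i,\lfloor t/w\rfloor}$. Then
\begin{equation}\label{steps}
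|\theta_{i,l}-\theta_{i,l-1}|\lw\delta,\qquad|\bar x_i'-\bar\theta_i|\lw\delta.
\end{equation}

An index $\nu=(i,l)$ with $l\ge1$ is called a window. We denote by $\Phi_\nu(\zeta;V)$, $N_\nu$ and $\cT_\nu$ the objects of Lemma \ref{lem:window} with parameters
\[
(x,\theta,u,z)=(x_{i,l-1},\theta_{i,l-1},u_i,\zeta_{i,0}).
\]
All the tubes lie in $\cB$. We also put $\Phi_{i,0}(\zeta;V)\coloneqq V(x_{i,0})$. Note that $\Phi_{i,l}$ depends on $\zeta$ only through the $\zeta_{i,l'}$ with $l'<l$.

When $Q<3$, the recursion $Z_\nu=\Phi_\nu(Z;V)$ defines a skeleton $Z=Z(V)$ of length $n$, with $|Z_\nu|\le Cw^{3/2}$. Its points $x_{i,l}$ lie on the true path of the $i$-th particle, and $\theta_{i,l}$ is the tangent there. We write $Z^k$ for the restriction of $Z$ to $l\le k$, and $\cF_k\coloneqq\sigma(Z^k)$.

\subsection{Admissible skeletons}
Fix $\varepsilon_0>0$. By Lemma \ref{lem:tangency} and inner regularity, there is a compact set $\cK$ of paths which carries at least $1-\varepsilon_0$ of the law of $(\Xi,\Theta)$, and whose elements have the prescribed initial data and satisfy $\Xi'=\Theta$ and \eqref{notangency}. Constants $C$ may now depend on $\cK$. For a skeleton of length $k$ let
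\[
d_k(\zeta)\coloneqq\inf_{(\Xi,\Theta)\in\cK}\ \max_i\ \sup_{t\le kw}\Big(|\delta^2\bar x_i(t)-\Xi_i(\delta^2t)|+|\bar\theta_i(t)-\Theta_i(\delta^2t)|\Big).
\]
The open set of \textit{admissible} skeletons is $\cO_k\coloneqq\{d_k<2\lambda\}$. We say that $(i,t)$ and $(j,t')$ are \textit{remote} if $i\neq j$ or $|t-t'|\ge s_0\delta^{-2}$. The constants $\lambda$ and $s_0$ are those of the next lemma.

\begin{lemma}\label{lem:geometry}
There are $\lambda,s_0>0$, depending only on $\cK$, such that every $\zeta\in\cO_k$ has the following properties.
\begin{itemize}
\item[i)] If $|t-t'|\le2s_0\delta^{-2}$, then $|\bar x_i(t)-\bar x_i(t')|\ge\frac12|t-t'|$.
\item[ii)] For all $i,j$ and $\rho>0$, the set of $(t,t')$ such that $(i,t)$ and $(j,t')$ are remote and $|\bar x_i(t)-\bar x_j(t')|\le\rho$ is covered by $C$ squares of side $C\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
By equicontinuity, choose $s_0$ such that the directions of the paths in $\cK$ oscillate by at most $\frac1{10}$ on intervals of length $2s_0$. By compactness and \eqref{notangency}, there is $\varepsilon\in(0,1)$ such that on $\cK$
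\[
|\Xi_i(s)-\Xi_j(s')|+|\Theta_i(s)\wedge\Theta_j(s')|\ge4\varepsilon\qquad\text{if }i\ne j\text{ or }|s-s'|\ge s_0.
\]
Take $\lambda\coloneqq\varepsilon/100$. Choose $s_1\le\lambda$ such that the directions oscillate by at most $\lambda$ on intervals of length $s_1$. Then i) follows from \eqref{steps}.

For ii), pick a path in $\cK$ within distance $2\lambda$ of the skeleton, and cover $[0,kw]^2$ by $C$ squares of side $s_1\delta^{-2}$. Consider a square containing a remote pair, with macroscopic times $s,s'$. If $|\Xi_i(s)-\Xi_j(s')|\ge2\varepsilon$, then $|\bar x_i-\bar x_j|\ge\varepsilon\delta^{-2}$ on the square. It matters only when $\rho\ge\varepsilon\delta^{-2}$, and then its side is at most $\rho$.

Otherwise $e\coloneqq\Theta_i(s)$ and $e'\coloneqq\Theta_j(s')$ satisfy $|e\wedge e'|\ge2\varepsilon$, so $|ae-be'|\ge\varepsilon(|a|+|b|)$ for all $a,b\in\R$. On the square, $\bar x_i'$ and $\bar x_j'$ are within $\varepsilon/10$ of $e$ and $e'$. Hence the map $(t,t')\mapsto\bar x_i(t)-\bar x_j(t')$ multiplies distances by at least $\varepsilon/2$ there. The preimage of a ball of radius $\rho$ thus has diameter at most $C\rho$.
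\end{proof}

We record two consequences for $\zeta\in\cO_k$. By i), a ball of radius $\rho\ge1$ contains length at most $C\rho$ of the polygons and meets at most $C\rho$ tubes. Summing over dyadic shells, we get for $b>0$ and $y\in\R^d$
\begin{equation}\label{tubesum}
\sum_{\nu\text{ window}}\ \sup_{x\in\cT_\nu}\jp{x-y}^{-1-b}\le C\Big\langle\mathrm{dist}\Big(y,\bigcup_\nu\cT_\nu\Big)\Big\rangle^{-b}.
\end{equation}
By ii), in the same way,
\begin{equation}\label{remotesum}
\sum_{i,j}\iint_{\text{remote}}\jp{\bar x_i(t)-\bar x_j(t')}^{-2-\kappa}\,dtdt'\le C.
\end{equation}

\subsection{Non-degeneracy of the window maps}
Fix $\zeta\in\cO_k$. We construct variations of the potential which move the $\Phi_\nu$ almost independently of one another. By \eqref{D}, $R$ is not constant, so there are $x_*,e_*\in\R^d$ with $e_*\cdot\nabla R(x_*)=1$. Put $N_{i,0}(V)\coloneqq e_*\cdot\nabla V(x_{i,0}+x_*)$. For all indices $\mu,\nu$ define
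\[
h_\mu(x)\coloneqq\E[N_\mu(V)V(x)],\qquad J_{\nu\mu}\coloneqq\partial_{h_\mu}\Phi_\nu(\zeta;V).
\]
For a window, $N_\mu$ and $h_\mu$ have $2(d-1)$ components, and sums over $\mu$ include the sum over components. In that case $h_\mu$ is $w^{-1/2}$ times a weighted integral of translates of $\nabla R$ along a segment of length $w$. Lemma \ref{lem:gradR}, \eqref{R} and \eqref{tubesum} therefore give
\begin{equation}\label{schur}
\sup_\mu\sum_{\nu}\|h_\mu\|_{C^2(\cT_\nu)}+\sup_{\nu}\sum_\mu\|h_\mu\|_{C^2(\cT_\nu)}+\sup_\mu\|h_\mu\|_{C^4(\R^d)}\lw1,
\end{equation}
where $\nu$ runs over the windows. For the second sum one covers $\cT_\nu$ by $Cw$ unit balls.

\begin{lemma}\label{lem:J}
If $\zeta\in\cO_k$ and $Q<3$, then $J$ is invertible and $\|J^{-1}\|_{\ell^1\to\ell^1}\le C$.
\end{lemma}
\begin{proof}
We show that $J$ differs from a uniformly invertible block diagonal matrix by a matrix whose absolute column sums tend to zero. By \eqref{first} and \eqref{schur}, we may replace $J_{\nu\mu}$ by $N_\nu(h_\mu)=\E[N_\nu\otimes N_\mu]$ in every row $\nu$ which is a window. The error in each column sum is $O_w(\delta)$.

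The diagonal entry of index $(i,0)$ is $h_{i,0}(x_{i,0})=1$. For a window with direction $\theta$, the bound $\int_\R\jp s|\Gamma(s\theta)|\,ds\le C$ gives
\[
\E[N_\nu\otimes N_\nu]=\begin{pmatrix}1&1/2\\1/2&1/3\end{pmatrix}\otimes2D(\theta)|_{\theta^\perp}+O(w^{-1}).
\]
The leading term is uniformly positive definite by \eqref{D}.

We turn to the entries off the diagonal. Let $\mu=(i,l)$ be a window and $I\coloneqq[(l-1)w,lw]$. The segments are within distance $1$ of the polygons. By Lemma \ref{lem:geometry} i) and \eqref{remotesum},
\[
\sum_{\nu\ne\mu\text{ window}}|\E[N_\nu\otimes N_\mu]|\le\frac Cw\Big(\int_I\int_{\R\setminus I}\jp{t-t'}^{-2-\kappa}dt'dt+1\Big)\le\frac Cw.
\]
The other $q$ entries of this column are $h_\mu(x_{j,0})=O(w^{-1/2})$, because $\nabla R$ is uniformly integrable along lines. Finally, let $\mu=(i,0)$. The rows which are windows contribute at most
\[
Cw^{-1/2}\sum_j\int_0^{kw}\jp{\bar x_j(t)-x_{i,0}}^{-2-\kappa}dt\le Cw^{-1/2},
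\]
and $h_\mu(x_{j,0})=O(\delta^2)$ for $j\neq i$.
\end{proof}

\subsection{Conditional expectations}
The next estimate takes the place of mixing. Let $y,y':\cO_k\to\cB$ be continuous, and let $|\alpha|\in\{1,2\}$ and $|\beta|\le1$. Define
\[
A_\zeta\coloneqq\partial^\alpha V(y(\zeta)),\qquad B_\zeta\coloneqq1\quad\text{or}\quad B_\zeta\coloneqq\partial^\beta V(y'(\zeta)),\qquad\gamma(\zeta)\coloneqq\E[A_\zeta B_\zeta].
\]
In the last expectation $\zeta$ is deterministic. For $1\le m\le\delta^{-1}$, let $\cO_k^m$ be the open set of $\zeta\in\cO_k$ for which $y(\zeta)$ is at distance greater than $m$ from all the tubes and all the starting points.

\begin{proposition}\label{prop:cond}
Uniformly in $k,m,y,y'$,
\[
\tE\,\Big|\,\tE\Big[\mathbf 1_{\{Z^k\in\cO_k^m\}}\big(A_{Z^k}B_{Z^k}-\gamma(Z^k)\big)\,\Big|\,\cF_k\Big]\Big|\lw m^{-|\alpha|-\kappa}.
\]
\end{proposition}
\begin{proof}
The left-hand side is the total variation of a finite signed measure on $\cO_k^m$. It is therefore enough to bound
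\begin{equation}\label{tested}
\E\big[\chi\,\Psi(Z^k)\big(A_{Z^k}B_{Z^k}-\gamma(Z^k)\big)\big]
\end{equation}
for $\Psi\in C_c(\cO_k^m)$ with $|\Psi|\le1$.

\textbf{Step 1}. \textit{Freezing the skeleton}. Let $\varrho_\epsilon$ denote a smooth probability density supported in the ball of radius $\epsilon\le1$, in the appropriate dimension. For $Q<3$ set
\[
K_\epsilon(\zeta,V)\coloneqq\prod_\nu\varrho_\epsilon\big(\zeta_\nu-\Phi_\nu(\zeta;V)\big).
\]
Since $|\Phi_\nu|+1<w^2$, integration in decreasing order of $l$ gives
\begin{equation}\label{massone}
\int K_\epsilon(\zeta,V)\,d\zeta=1.
\end{equation}
By induction on $l$ and the continuity of $\Phi_\nu$ in $\zeta$, the support of $K_\epsilon(\cdot,V)$ shrinks to $Z^k(V)$ as $\epsilon\to0$, with $\delta$ fixed. By dominated convergence and Fubini's theorem, \eqref{tested} equals
\begin{equation}\label{frozen}
\lim_{\epsilon\to0}\int\Psi(\zeta)\,\E\big[\chi K_\epsilon(\zeta,V)\big(A_\zeta B_\zeta-\gamma(\zeta)\big)\big]\,d\zeta.
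\end{equation}

\textbf{Step 2}. \textit{Two integrations by parts}. Fix $\zeta\in\cO_k^m$ and $\epsilon$, and drop them from the notation. Let $h(x)\coloneqq\E[AV(x)]=(\partial^\alpha R)(y-x)$. Since $\partial_hB=\gamma$, formula \eqref{ibp} gives
\[
\E[\chi K(AB-\gamma)]=\E[KB\,\partial_h\chi]+\E[\chi B\,\partial_hK].
\]
On $\{Q<3\}$ define $c\coloneqq J^{-1}(\partial_h\Phi_\nu)_\nu$. The kernel $K$ depends on $V$ only through the $\Phi_\nu$, so $\partial_hK=\sum_\mu c_\mu\partial_{h_\mu}K$. We apply \eqref{ibp} again, now with $N_\mu$, to move the derivatives off $K$:
\begin{equation}\label{twice}
\E[\chi K(AB-\gamma)]=\E\Big[K\Big(B\,\partial_h\chi+\sum_\mu\big(N_\mu\,\chi Bc_\mu-\partial_{h_\mu}(\chi Bc_\mu)\big)\Big)\Big].
\end{equation}
Both uses of \eqref{ibp} are legitimate by \eqref{cutoff} and Lemmas \ref{lem:window} and \ref{lem:J}, since $\chi$ vanishes for $Q\ge2$.

\textbf{Step 3}. \textit{Estimates on $c$}. Put
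\[
[h]\coloneqq\sum_i|h(x_{i,0})|+\sum_{\nu\text{ window}}\Big(\sup_{\cT_\nu}|\nabla h|+\delta\|h\|_{C^2(\cT_\nu)}\Big).
\]
By \eqref{R} and Lemma \ref{lem:gradR},
\[
|\nabla h(x)|\le C\jp{x-y}^{-1-|\alpha|-\kappa},\qquad|h(x)|+|\nabla^2h(x)|\le C\jp{x-y}^{-|\alpha|-\kappa}.
\]
Using \eqref{tubesum} and $\delta\le m^{-1}$, we find $[h]\le Cm^{-|\alpha|-\kappa}$. By \eqref{first} and Lemma \ref{lem:J},
\begin{equation}\label{cbound}
\|c\|_{\ell^1}\lw[h].
\end{equation}
Differentiating the relation $Jc=\partial_h\Phi$ gives
\[
(J\,\partial_{h_\mu}c)_\nu=\partial_{h_\mu}\partial_h\Phi_\nu-\sum_{\mu'}c_{\mu'}\,\partial_{h_\mu}\partial_{h_{\mu'}}\Phi_\nu.
\]
The right-hand side vanishes unless $\nu$ is a window. By Lemma \ref{lem:J}, \eqref{second}, \eqref{schur} and \eqref{cbound},
\begin{align}
\sum_\mu|\partial_{h_\mu}c_\mu|&\le\sum_\mu\|\partial_{h_\mu}c\|_{\ell^1}\notag\\
&\lw\delta\sum_{\nu}\Big(\sum_\mu\|h_\mu\|_{C^2(\cT_\nu)}\Big)\Big(\|h\|_{C^2(\cT_\nu)}+\sum_{\mu'}|c_{\mu'}|\,\|h_{\mu'}\|_{C^2(\cT_\nu)}\Big)\lw[h].\label{divbound}
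\end{align}

\textbf{Step 4}. \textit{Conclusion}. On $\{Q\le2\}$, each of $B$, $N_\mu$, $\partial_{h_\mu}B$ and $\partial_{h_\mu}\chi$ is $O_w(1)$, by \eqref{cutoff} and \eqref{schur}. Inserting \eqref{cbound} and \eqref{divbound} in \eqref{twice}, we obtain, uniformly in $\epsilon$,
\[
\E[\chi K(AB-\gamma)]\lw m^{-|\alpha|-\kappa}\,\E\big[K\mathbf 1_{\{Q\le2\}}\big]+\E\big[K\mathbf 1_{\{1\le Q\le2\}}\big].
\]
We integrate in $\zeta$ using \eqref{massone}. It follows that \eqref{frozen} is $O_w(m^{-|\alpha|-\kappa}+\delta^{10})$, and $\delta^{10}\le m^{-|\alpha|-\kappa}$.
\end{proof}

\section{Convergence to the Landau diffusion}\label{sec:conv}

\subsection{Computation of the drift}
We work under $\tP$. The true paths are parametrized by $t\in[0,nw]$, where $t=(l-1)w+s$ in the $l$-th window and $s$ is the variable of \eqref{graph}. Let $x_i(t)$ and $\theta_i(t)$ be the position and the unit tangent, and write $\theta=(\theta_i)_i$. The derivative of arc length with respect to $t$ is $\sqrt{1+|y'|^2}=1+O_w(\delta^2)$. Hence \eqref{ray} gives
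\begin{equation}\label{ode}
\begin{aligned}
x_i'&=\theta_i+O_w(\delta^2),\\
\theta_i'&=-\delta u_i^{-2}\Big(1+2\delta u_i^{-2}\big(V(x_i)-V(x_{i,0})\big)\Big)\Pi_{\theta_i}\nabla V(x_i)+O_w(\delta^3).
\end{aligned}
\end{equation}
Define the stopping time $\tau\coloneqq\min\{k\le n:d_k(Z^k)\ge\lambda\}$, with $\min\emptyset=\infty$. We use the dyadic lags $m\in\{\ell,2\ell,4\ell,\dots,m_*\}$, where
\[
\ell\coloneqq\delta^{-1/5},\qquad\delta^{-1+\kappa/4}\le m_*<2\delta^{-1+\kappa/4}.
\]
For $t\in[m_*,nw]$ put $k(t,m)\coloneqq\lfloor(t-m)/w\rfloor$ and $k_*=k_*(t)\coloneqq k(t,m_*)$. Given $\varphi\in C^\infty((\Sd)^q)$, let
\[
\xi(t)\coloneqq\mathbf 1_{\{k_*(t)<\tau\}}\Big(\frac d{dt}\varphi(\theta(t))-\delta^2\mathcal G\varphi(\theta(t))\Big),\qquad\hat\xi(t)\coloneqq\tE\big[\xi(t)\,\big|\,\cF_{k_*(t)}\big].
\]
We set $\xi=\hat\xi=0$ for $t<m_*$. By \eqref{ode}, $|\xi|\lw\delta$.

\begin{proposition}\label{prop:drift}
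We have $\displaystyle\tE\int_0^{nw}|\hat\xi(t)|\,dt\lw\delta^{\kappa/5}$.
\end{proposition}
\begin{proof}
\textbf{Step 1}. \textit{Times near a crossing}. Let $\mathcal A_t\in\cF_{k_*}$ be the event that $k_*<\tau$ and that
\[
|x_{i,k_*}-\bar x_j(t')|>10m_*\quad\text{whenever $t'\le k_*w$ and $(i,k_*w)$, $(j,t')$ are remote}.
\]
Apply Lemma \ref{lem:geometry} ii) to the skeleton of length $(\tau-1)\wedge n$. It shows that the times $t$ for which $k_*<\tau$ but $\mathcal A_t$ fails form a set of measure at most $Cm_*$. Their contribution is $O_w(\delta m_*)=O_w(\delta^{\kappa/4})$.

We now fix $t$ and write $Y\approx Y'$ if
\[
\tE\,\Big|\,\tE\big[\mathbf 1_{\mathcal A_t}(Y-Y')\,\big|\,\cF_{k_*}\big]\Big|\lw\delta^{2+\kappa/5}.
\]
Since $nw\le C\delta^{-2}$, it remains to prove that $\frac d{dt}\varphi(\theta(t))\approx\delta^2\mathcal G\varphi(\theta(t))$.

\textbf{Step 2}. \textit{Extrapolation}. For a lag $m$ and $k=k(t,m)$, set
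\[
\theta_i^m\coloneqq\theta_{i,k},\qquad x_i^m\coloneqq x_{i,k}+(t-kw)\theta_{i,k}.
\]
These are continuous functions of $Z^k$. By \eqref{ode} and \eqref{eta},
\begin{equation}\label{extrap}
|\theta_i^m-\theta_i(t)|\lw\delta m,\qquad|x_i^m-x_i(t)|\lw\delta m^2,\qquad|x_i^m-x_i(t)|\le m/20.
\end{equation}

Suppose that $\mathcal A_t$ occurs. Between the indices $k_*$ and $\lceil t/w\rceil$, both $\delta^2\bar x_i$ and $\bar\theta_i$ change by $O_w(\delta m_*)=o(1)$. As $d_{k_*}<\lambda$ and $\cK$ is equicontinuous, $Z^k$ is admissible for all $k\le\lceil t/w\rceil$. Moreover,
\begin{equation}\label{far}
\begin{aligned}
|\bar x_i(t)-\bar x_i(t')|&\ge m/2&&\text{for }t'\le t-m,\\
|\bar x_i(t)-\bar x_j(t')|&\ge6m_*&&\text{for }t'\le t,\ j\ne i.
\end{aligned}
\end{equation}
Indeed, when $t-t'\le2s_0\delta^{-2}$ the first bound is Lemma \ref{lem:geometry} i). In all other cases we use the definition of $\mathcal A_t$ and the fact that each polygon moves by at most $2m_*$ during $[k_*w,t]$.

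It follows that every point within distance $m/10$ of $x_i(t)$ is at distance greater than $m/4$ from the tubes and starting points of $Z^{k(t,m)}$. On $\mathcal A_t$ we may thus apply Proposition \ref{prop:cond}, with $k=k(t,m)$ and with $m/4$ in place of $m$, at the point $x_i^m$. If $m<m_*$, we may also apply it at any point of the segment $[x_i^m,x_i^{2m}]$. Further conditioning on $\cF_{k_*}\subset\cF_k$ can only decrease the $L^1$ norm.

\textbf{Step 3}. \textit{The first order term}. Put $g_i\coloneqq u_i^{-2}\nabla_{\theta_i}\varphi$ and
\[
G\coloneqq\sum_ig_i(\theta(t))\cdot\nabla V(x_i(t)),\qquad G^m\coloneqq\sum_ig_i(\theta^m)\cdot\nabla V(x_i^m).
\]
By \eqref{ode},
\begin{equation}\label{split}
\frac d{dt}\varphi(\theta(t))=-\delta G^\ell-\delta(G-G^\ell)-2\delta^2H+O_w(\delta^3),
\end{equation}
where
\[
H\coloneqq\sum_iu_i^{-2}\big(V(x_i(t))-V(x_{i,0})\big)\,g_i(\theta(t))\cdot\nabla V(x_i(t)).
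\]
We claim that $\delta G^\ell\approx0$. Write $G^\ell=G^{m_*}+\sum_{m<m_*}(G^m-G^{2m})$, and use Proposition \ref{prop:cond} with $B=1$, so that $\gamma=0$. The conditional expectation of $\mathbf 1_{\mathcal A_t}G^{m_*}$ has $L^1$ norm $O_w(m_*^{-1-\kappa})=O_w(\delta^{1+\kappa/2})$. Next,
\begin{align*}
G^m-G^{2m}={}&\sum_i\big(g_i(\theta^m)-g_i(\theta^{2m})\big)\cdot\nabla V(x_i^m)\\
&+\sum_i\int_0^1g_i(\theta^{2m})\cdot\nabla^2V\big(x_i^{2m}+\sigma(x_i^m-x_i^{2m})\big)(x_i^m-x_i^{2m})\,d\sigma.
\end{align*}
The coefficients of $\nabla V$ and $\nabla^2V$ are $\cF_{k(t,m)}$-measurable. By \eqref{extrap} they are $O_w(\delta m)$ and $O_w(\delta m^2)$. The conditional expectation of $\mathbf 1_{\mathcal A_t}(G^m-G^{2m})$ thus has $L^1$ norm
\[
O_w\big(\delta m\cdot m^{-1-\kappa}+\delta m^2\cdot m^{-2-\kappa}\big)=O_w(\delta m^{-\kappa}).
\]
The sum over the dyadic lags is $O_w(\delta\ell^{-\kappa})=O_w(\delta^{1+\kappa/5})$, which proves the claim.

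\textbf{Step 4}. \textit{The second order terms}. Let $s\coloneqq t-k(t,\ell)w\in[\ell,2\ell]$ and
\[
F_j(\sigma)\coloneqq u_j^{-2}\,\Pi_{\theta_j^\ell}\nabla V(x_j^\ell-\sigma\theta_j^\ell).
\]
Integrating \eqref{ode} over $[t-s,t]$, we get
\begin{align*}
\theta_j(t)-\theta_j^\ell&=-\delta\int_0^sF_j(\sigma)\,d\sigma+O_w(\delta^2\ell^3),\\
x_j(t)-x_j^\ell&=-\delta\int_0^s\sigma F_j(\sigma)\,d\sigma+O_w(\delta^2\ell^4).
\end{align*}
By Taylor's formula, up to an error $O_w(\delta^3\ell^4)=O_w(\delta^{2+1/5})$, the term $-\delta(G-G^\ell)$ equals
\begin{equation}\label{quadratic}
\delta^2\sum_i\int_0^s\Big(\sum_j\big[(F_j(\sigma)\cdot\nabla_{\theta_j})g_i\big](\theta^\ell)\cdot\nabla V(x_i^\ell)+\sigma\,g_i(\theta^\ell)\cdot\nabla^2V(x_i^\ell)F_i(\sigma)\Big)d\sigma.
\end{equation}
We apply Proposition \ref{prop:cond}, taking for $A$ the derivative of $V$ at $x_i^\ell$ and for $B$ the derivative of $V$ contained in $F_j(\sigma)$. This replaces each product by the corresponding covariance,
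\[
\E[\partial_bV(x)\partial_aV(x')]=\Gamma_{ab}(x-x'),\qquad\E[\partial_b\partial_cV(x)\partial_aV(x')]=\partial_c\Gamma_{ab}(x-x').
\]
The total error is $O_w\big(\delta^2(\ell\cdot\ell^{-1-\kappa}+\ell^2\cdot\ell^{-2-\kappa})\big)=O_w(\del^{2+\kappa/5})$. By \eqref{far}, the terms with $j\ne i$ are $O(\delta^2\ell m_*^{-2-\kappa})$ and can be dropped. By the product rule, the remaining terms add up to
\[
\delta^2\sum_iu_i^{-4}\int_0^s\mathrm{div}_{\theta_i}\big(\Gamma(\sigma\theta_i)\nabla_{\theta_i}\varphi\big)\Big|_{\theta=\theta^\ell}\,d\sigma=\delta^2\mathcal G\varphi(\theta^\ell)+O(\delta^2\ell^{-1-\kappa}),
\]
where \eqref{R} bounds the integral over $\sigma>s$. In view of \eqref{extrap}, we conclude that $-\delta(G-G^\ell)\approx\delta^2\mathcal G\varphi(\theta(t))$.

Finally, replacing $(x_i(t),\theta(t))$ by $(x_i^\ell,\theta^\ell)$ in $H$ costs $O_w(\delta\ell^2)$. We apply Proposition \ref{prop:cond} with $A=\partial_aV(x_i^\ell)$ and with $B=V(x_i^\ell)$ or $B=V(x_{i,0})$. The covariances are $\partial_aR(0)=0$ and $\partial_aR(x_i^\ell-x_{i,0})$. The latter is $O(\ell^{-1-\kappa})$ by \eqref{far} and Lemma \ref{lem:gradR}. Hence $\delta^2H\approx0$, and the proposition follows from \eqref{split}.
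\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1}. \textit{Approximate martingales}. For $\varphi$ as above and $k\le n$, let
\begin{align*}
Y_k&\coloneqq\varphi\big(\theta((k\wedge\tau)w)\big)-\varphi(\theta(0))-\delta^2w\sum_{l<k\wedge\tau}\mathcal G\varphi(\theta(lw)),\\
M_k&\coloneqq\tE\Big[\int_0^{nw}(\xi-\hat\xi)\,dt\,\Big|\,\cF_k\Big].
\end{align*}
Then $M_k$ is a martingale and $Y_k$ is $\cF_k$-measurable. The condition $k_*(t)<\tau$ means $t<\tau w+m_*$, so $\int_0^{kw}\xi\,dt=Y_k+O_w(\delta m_*)$.

We split the integral defining $M_k$ into three parts. For $t\le kw$, the variable $\hat\xi(t)$ is $\cF_k$-measurable. The interval $[kw,kw+m_*]$ contributes $O_w(\delta m_*)$. For $t\ge kw+m_*$ we have $k_*(t)\ge k$, and hence $\tE[\xi(t)-\hat\xi(t)\,|\,\cF_k]=0$. By Proposition \ref{prop:drift} and \eqref{eta},
\begin{equation}\label{approxmart}
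\tE\max_{k\le n}|M_k-Y_k|\lw\delta m_*+\tE\int_0^{nw}|\hat\xi|\,dt\lw\delta^{\kappa/5},
\end{equation}
and the left-hand side tends to zero.

\textbf{Step 2}. \textit{Identification of the limit}. Define $\widehat\Theta^\delta$ on $[0,L+1]$ as follows. For $s\le\delta^2w(\tau\wedge n)$ put $\widehat\Theta^\delta(s)\coloneqq\bar\theta(s/\delta^2)$. After that time, continue the process as a diffusion with generator $\mathcal G$, driven by independent noise. Its jumps are $O_w(\delta)$. By \eqref{approxmart}, for every smooth $\varphi$ the process
\[
\varphi(\widehat\Theta^\delta(s))-\int_0^s\mathcal G\varphi(\widehat\Theta^\delta(s'))\,ds'
\]
differs from a martingale by a process whose supremum tends to zero in $L^1$. The filtration is the same for all $\varphi$.

Apply this to the coordinate functions. For stopping times $\sigma\le\sigma'\le\sigma+a$, since the directions are unit vectors,
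\[
\tE|\widehat\Theta^\delta(\sigma')-\widehat\Theta^\delta(\sigma)|^2=-2\,\tE\big[\widehat\Theta^\delta(\sigma)\cdot\big(\widehat\Theta^\delta(\sigma')-\widehat\Theta^\delta(\sigma)\big)\big]\le Ca+o(1).
\]
By Aldous' criterion \cite{Aldous} the family is tight in the Skorokhod space. Every limit point is continuous and solves the martingale problem for $\mathcal G$. This problem is well posed, because $\mathcal G$ is a smooth elliptic operator on a compact manifold \cite{SV}. Setting $\widehat\Xi_i^\delta(s)\coloneqq X_i^{\mathrm{in}}+\int_0^s\widehat\Theta_i^\delta$, we conclude that $(\widehat\Xi^\delta,\widehat\Theta^\delta)$ converges in law to $(\Xi,\Theta)$. Since the limit is continuous, the convergence holds for the uniform topology.

\textbf{Step 3}. \textit{Removal of the stopping time}. Up to the time $\delta^2w(\tau\wedge n)$, the process $(\widehat\Xi^\delta,\widehat\Theta^\delta)$ is uniformly within $O_w(\delta)$ of the rescaled polygons, by \eqref{steps}. The same holds for the rescaled true paths
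\begin{equation}\label{rescaled}
s\longmapsto\big(\delta^2x_i(s/\delta^2),\theta_i(s/\delta^2)\big)_i.
\end{equation}
On $\{\tau\le n\}$, the distance of $(\widehat\Xi^\delta,\widehat\Theta^\delta)$ from $\cK$ is therefore at least $\lambda/2$. The portmanteau theorem gives
\[
\limsup_{\delta\to0}\tP(\tau\le n)\le\varepsilon_0.
\]
The process \eqref{rescaled} does not depend on $\varepsilon_0$, which is arbitrary. Hence it converges in law to $(\Xi,\Theta)$ on $[0,L]$.

It remains to return to physical time. The speed of the $i$-th particle is $u_i+O_w(\delta)$. At a macroscopic time $s\le T$, its rescaled path parameter is thus $u_is+O_w(\delta)$. It follows that $(X_i^\delta,U_i^\delta)_i$ converges in law to $s\mapsto(\Xi_i(u_is),u_i\Theta_i(u_is))_i$. These are independent Landau diffusions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Let $\mathsf Z^\delta(t,z)$ be the characteristic \eqref{char} starting from $z\in\R^{2d}$. Then
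\[
I^\delta\coloneqq\int_{\R^{2d}}\psi f^\delta(t)\,dxdv=\int_{\R^{2d}}\psi(\mathsf Z^\delta(t,z))f^{\mathrm{in}}(z)\,dz.
\]
Put $I\coloneqq\int\psi f(t)\,dxdv$. Almost every pair of initial data has distinct positions and nonzero velocities. Theorem \ref{thm:main} with $q=1$ and $q=2$, together with dominated convergence, gives $\E I^\delta\to I$ and $\E(I^\delta)^2\to I^2$. Hence $I^\delta\to I$ in $L^2(\PP)$.
\end{proof}

\begin{remark}
We do not claim that \eqref{R} is optimal. The matrix $D$ is already defined when $\Gamma$ is integrable along lines, and \eqref{R} excludes covariances which both oscillate and decay slowly. For example, Berry's monochromatic wave has a covariance whose derivatives decay like $|x|^{-(d-1)/2}$, so it is covered only when $d\ge8$. The proof also relies on Gaussianity, through \eqref{ibp}, and it gives no rate of convergence.
\end{remark}

\end{document}
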